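# Hole probabilities and counting statistics of the Gaussian entire function: non-circular holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the probability that the Gaussian entire function of intensity $n/\pi$ has no zeros in a domain without rotational symmetry. The domain has analytic boundary and is strictly disk-like in the sense of Nishry and Wennman, who found the leading term. We show that this probability equals
$$\exp\Big(C_1n^2+C_2n\ln n+C_3n+C_4(\ln n)^2+C_5\ln n+C_6+\mathcal F_n+o(1)\Big),$$
and we compute all the terms. The shape of the hole first appears in $C_3$, through the Schwarzian derivative of the Riemann map. The bounded oscillating term $\mathcal F_n$ comes from a Gaussian average of a Jacobi theta function. We also prove that, given the hole, the number of zeros gathered around it has fluctuations of order $1$, and we find their oscillating law.

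## 1. Introduction and statement of results

For rotation-invariant determinantal Coulomb gases, hole probabilities and counting statistics are known up to the constant term. When a hard wall splits the gas in two, a theta function appears at this order. This was proved by Charlier [Ch] and by Ameur, Charlier, Cronvall and Lenells [ACCL]; see also [No], and [AC] for soft edges. Here we carry the mechanism of [ACCL] over to a problem that is neither determinantal nor rotation-invariant.

The Gaussian entire function is
$$F(z)=\sum_{k\ge0}\xi_ka_kz^k,\qquad a_k^2=\frac{n^k}{k!},$$
where $n>0$ is a large real parameter and the $\xi_k$ are independent standard complex Gaussians. Its zeros form a translation-invariant process with intensity $n\,dA$, where $dA=d^2z/\pi$. Let $H$ be the event that $F$ has no zeros in a given domain $D$.

For a disk of radius $r/\sqrt n$, Sodin and Tsirelson [ST] showed that $-\ln\mathbb P(H)$ is of order $r^4$, and Nishry [Ni] found the constant $e^2/4$. Ghosh and Nishry [GN] obtained the error $\mathcal O(r^2\ln^2r)$. They also discovered that the hole is surrounded by a *forbidden region* containing few zeros; see [Du] for other radial weights. Non-circular holes were studied by Nishry and Wennman [NW], using the large deviation functional of [ZZ]. They proved that the forbidden region is a disk exactly when $D$ is *disk-like*. In that case the leading term of $\ln\mathbb P(H)$ depends only on the conformal radius of $D$. To our knowledge, no further term has been published for a non-circular hole. We determine $\mathbb P(H)$ up to a factor $1+o(1)$.

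Let $D\ni0$ be a Jordan domain with analytic boundary, and let $\varphi:D\to\mathbb D$ be the Riemann map with $\varphi(0)=0$, $\varphi'(0)>0$. A dilation of $D$ only changes $n$, so we normalize $\varphi'(0)=\sqrt e$. Put $\kappa(z)=\ln\big(\sqrt e\,z/\varphi(z)\big)$, with $\kappa(0)=0$. We assume that, for some $\epsilon_\star>0$,
$$2\,\mathrm{Re}\,\kappa(z)\le(1-\epsilon_\star)|z|^2,\qquad z\in\overline D.\tag{1.1}$$
With $\epsilon_\star=0$ this is the definition of a disk-like domain in [NW]. On $\partial D$, (1.1) gives $1+\ln|z|^2<|z|^2$. Hence $\partial D$ misses the unit circle, and $\overline D\subset\mathbb D$ by the Schwarz lemma. At the origin, (1.1) gives
$$\kappa(z)=\tfrac\beta2z^2+\kappa_3z^3+\kappa_4z^4+\cdots,\qquad|\beta|<1.$$
The Schwarzian derivative of $\varphi$ at $0$ is $-3\beta$.

Examples are plentiful. Take any $\kappa$ holomorphic near $\overline{\mathbb D}$ with $\kappa(0)=\kappa'(0)=0$ and $|\kappa|<\frac12$ on $\overline{\mathbb D}$. By Rouché's theorem and the Schwarz lemma, $D=\{z\in\mathbb D:|\sqrt e\,ze^{-\kappa(z)}|<1\}$ satisfies our assumptions.

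Our formulas involve the following objects. The forbidden annulus is $A=\mathbb D\setminus\overline D$. Let $\psi$ map it conformally onto $\{e^{-\lambda/2}<|w|<1\}$, preserving the unit circle, and set $\ell=\ln|\psi|^2$. By Grötzsch's inequality, $\lambda\le1$, with equality only if $D$ is a disk centered at $0$.

Let $e_0=1/z$. For $k\ge1$ let $e_k=\sqrt k\,z^{k-1}$, and let $e_{-k}$ be the principal part at $0$ of $\sqrt k\,\varphi^{-k-1}\varphi'$. Define
$$\mathcal K=\lim_{J\to\infty}\det\Big(\int_Ae_j\overline{e_k}\,dA\Big)_{j,k=-J}^J .$$
With $\tau=2\pi i/\lambda$, and $\theta_1$ the odd Jacobi theta function with zero set $\mathbb Z+\tau\mathbb Z$, put
$$\Theta(s)=\frac{\pi\,\theta_1(s;\tau)}{\theta_1'(0;\tau)\sin\pi s},\qquad\Psi(y)=\frac1{\sqrt{2\pi}}\int_{\mathbb R}\Theta(y+iv)e^{-v^2/2}dv .$$
Finally, let $X_k$, $k\in\mathbb Z$, be independent, with densities proportional to $e^{kx}$ on $(-\lambda,0)$, and let $X=\sum_k(X_k-\mathbb EX_k)$. The next lemma is proved in Appendix A.

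**Lemma 1.1.** *The limit $\mathcal K$ exists and is positive. The function $\Psi$ is continuous, positive and $1$-periodic. Moreover,*
$$\mathbb Ee^{sX}=e^{\lambda s^2/2}\Theta(s),\qquad\frac1{2\pi}\int_{\mathbb R}\Theta(iv)e^{ivy-v^2/2}dv=\frac{e^{-y^2/2}}{\sqrt{2\pi}}\Psi(y).\tag{1.2}$$

Write $m=(1-|\beta|^2)^{-1/2}$, $\chi=m^2-1$, $\Delta=e^2-\frac94|\beta|^2$, and
$$\begin{aligned}\mathcal I={}&\frac\chi2-\ln\big(m\sqrt\Delta\big)+m^4\Big(\frac{e^2-1}2|\beta|^2-\frac{|\beta|^4}4-7\,\mathrm{Re}(\bar\beta^2\kappa_4)\Big)\\&-6m^6\big(|\kappa_3|^2+\mathrm{Re}(\bar\beta^3\kappa_3^2)\big)-\frac{8m^4}\Delta\big(2e|\beta\kappa_3|^2+3\,\mathrm{Re}(\bar\beta^3\kappa_3^2)\big).\end{aligned}$$

**Theorem 1.2 (Hole probability).** *Let $D$ have analytic boundary and satisfy (1.1). As $n\to+\infty$,*
$$\mathbb P(H)=\exp\Big(C_1n^2+C_2n\ln n+C_3n+C_4(\ln n)^2+C_5\ln n+C_6+\mathcal F_n+o(1)\Big),$$
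*where, with $c_\star=C_3-\chi$,*
$$C_1=-\frac14,\quad C_2=\frac12,\quad C_3=\frac12\ln\frac{2\pi(1-|\beta|^2)}e,\quad C_4=-\frac18,\quad C_5=-\frac{c_\star}2-\frac1{12},$$
$$C_6=\zeta'(-1)-\frac{\ln2\pi}2-\frac{c_\star^2}2+\chi+\mathcal I+\ln\mathcal K,$$
$$\mathcal F_n=\ln\Psi(\Lambda_n),\qquad\Lambda_n=n-\tfrac12\ln n-c_\star .$$

**Remark 1.3** (Dependence on the shape). The ratio of $\mathbb P(H)$ to the hole probability of the disk with the same conformal radius is $(1-|\beta|^2)^{n/2}n^{\mathcal O(1)}$. If $D$ is invariant under a rotation about $0$ of order at least $3$, then $\beta=0$, and the ratio stays between two positive constants.

For $y\in(-\lambda,0)$, let $\mathrm N(y)$ be the number of zeros enclosed by the curve $\{\ell=y\}$, and put
$$\nu(y)=\#\{k\ge1:X_k<y\}-\#\{k\le0:X_k\ge y\}.$$
We write $\langle\Lambda_n\rangle$ for the fractional part of $\Lambda_n$.

**Theorem 1.4 (Counting statistics).** *Assume in addition that $D$ is not a disk. Fix $y_1,\dots,y_q\in(-\lambda,0)$ and $k_1,\dots,k_q\in\mathbb Z$. As $n\to+\infty$,*
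$$\mathbb P\big(\mathrm N(y_j)=\lfloor\Lambda_n\rfloor+k_j\text{ for all }j\,\big|\,H\big)=\frac{\mathbb E[w_n;\ \nu(y_j)=k_j\text{ for all }j]}{\mathbb E[w_n]}+o(1),$$
*where $w_n=\exp\big(-\frac{(X+\langle\Lambda_n\rangle)^2}{2(1-\lambda)}\big)$. In particular, given $H$, the number of zeros in any compact subset of $A$ is tight.*

**Remark 1.5.** We do not treat holes with corners, the borderline case $\epsilon_\star=0$, or holes whose forbidden region is not a disk.

**Outline of proof.** The idea we take from [ACCL] is that a radial determinantal gas with two hard walls splits into independent modes. All but a few modes stick to one wall or the other, and the product over the crossover is a theta function. The $X_k$ are our modes.

To reach such a gas, we use that $a_k$ is almost constant near $k=n$. On the hole event this lets us compare $F$ with $f(z)=\sum\xi_kz^k$, whose zeros are determinantal by a theorem of Peres and Virág [PV]. Weighting by a large negative power of $|f(0)|$ gives a gas in $A$ with two hard walls. Its determinant is analyzed with Faber polynomials, a classical tool used for a single wall in [JV]. Up to a constant and a Gaussian factor, the result is conformally invariant and can be computed on a round annulus (Lemma 2.3). Bergman spaces of multiply connected domains arise similarly in [BGNW]. A local limit theorem removes the weight (Lemma 2.6). A lower bound for $|F|$ near $\partial D$ justifies the comparison (Lemma 2.7).

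## 2. Proof of Theorem 1.2

The letters $c,C$ denote positive constants that may change. For a series $F=\sum c_kz^k$, we write $F_M$ for its Taylor polynomial of degree $M$. Set
$$N=\lfloor\Lambda_n\rfloor-1,\quad K=\lceil\ln^6n\rceil,\quad L=N-2K,\quad M=N+K,\quad\delta=n^{-4},$$
$$\Pi=m^{-N-1}e^{\chi(n-N)}\prod_{k=1}^N\frac{e^k}{a_k^2}.$$
Let $b_-=a_L$ and $b_+=\max_ka_k$. By Stirling's formula,
$$b_-\le a_k\le b_+\quad(L\le k\le M),\qquad b_\pm^2=\frac{e^n}{\sqrt{2\pi n}}\big(1+\mathcal O(K^2/n)\big)\asymp e^N.\tag{2.1}$$
Let $\mathbb P_\pm$ be the law of the series obtained from $F$ by replacing $a_k$ with $b_\pm$ for all $k>L$.

Let $D_\eta=\{|\varphi|<1+\eta\}$, and let $H_\eta$ be its hole event. Up to and including Lemma 2.6, we let $D,H,\varphi$ stand for $D_\eta,H_\eta,\varphi/(1+\eta)$, where $|\eta|\le\delta$. This leaves $\kappa=\ln(z\varphi'(0)/\varphi)$ unchanged and multiplies $\varphi'(0)^{N^2}$ by $1+o(1)$. The other objects depend continuously on $\eta$, and all estimates are uniform in $\eta$.

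Put $B_w(z)=\frac{z-w}{1-\bar wz}$.

**Lemma 2.1** (From [ZS] and [Kr]). *Let $z_1,\dots,z_d$ have the probability law $\prod_{i<j}|z_i-z_j|^2\prod_jdA(z_j)$ on $\mathbb D^d$, which is the eigenvalue law of a $d\times d$ corner of a Haar matrix in $U(d+1)$. Up to a random unimodular factor, $f_d=\sqrt d\prod_jB_{z_j}$ converges in law to $f=\sum\xi_kz^k$ as $d\to\infty$, locally uniformly in $\mathbb D$.*

Let $\mu$ be a real signed measure with compact support in $D$, and let $u_1,\dots,u_q\in\mathbb R$. Define
$$V(z)=2\int\ln|B_w(z)|\,d\mu(w),\qquad U=\sum_ju_j\mathbf 1_{\{\ell<y_j\}},\qquad u=\sum_ju_j,$$
$$\mathsf C(z,w)=2\ln\Big|\frac{\varphi(z)-\varphi(w)}{z-w}\cdot\frac{1-z\bar w}{1-\varphi(z)\overline{\varphi(w)}}\Big|.$$
Our estimates will be uniform when the support of $\mu$ stays in a compact subset of $D$, and the total variation of $\mu$ and the $u_j$ stay bounded. The function $-\mathsf C(\cdot,w)$ is harmonic near $\overline D$ and equals $2\ln|B_w|$ on $\partial D$. So there is a zero-free holomorphic function $S$ near $\overline D$, with $S(0)>0$, such that
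$$\ln|S|^2=u-\int\mathsf C(\cdot,w)\,d\mu(w),\qquad|S|^2=e^{V+U}\ \text{ on }\partial D.\tag{2.2}$$

Let $\mathcal H$ be the space of holomorphic functions in $L^2(A,e^{V+U}dA)$. For $k\ge0$, let $x_k$ be the principal part at $0$ of $\hat x_k=\varphi^{-k-1}\varphi'/S$, and put $e_{-k}=\sqrt{\max(k,1)}\,x_k$. For $k\ge1$ keep $e_k=\sqrt k\,z^{k-1}$. When $V=U=0$ this agrees with Section 1. The functionals
$$g\mapsto\frac1{2\pi i}\oint gS\varphi^k\,dz\quad(k\ge0),\qquad g\mapsto\frac1{2\pi i}\oint gz^{-k}dz\quad(k\ge1)\tag{2.3}$$
are taken along a contour in $A$ close to $\partial D$. They are continuous on $\mathcal H$ and dual to the system formed by the $x_k$ and the $z^{k-1}$.

**Lemma 2.2.** *Let $g$ be $1$ or $\ell$. Let $g_k$ be its value on $\partial D$ if $k\le0$, and on $\partial\mathbb D$ if $k\ge1$. Then*
$$\langle ge_k,e_l\rangle=g_k\delta_{kl}+\mathcal O\Big(\frac1{(1+|k|+|l|)(1+|k-l|)^2}\Big),\qquad\|(\ell-\ell_k)e_k\|=\mathcal O\Big(\frac1{1+|k|}\Big).\tag{2.4}$$
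*The $e_k$ form a Riesz basis of $\mathcal H$, with uniform constants. If $V=U=0$, their Gram matrix differs from the identity by a trace class matrix.*

*Proof.* Fix a small $\epsilon>0$. On $\{|\varphi|\le1+2\epsilon\}$,
$$R_k(z):=\hat x_k(z)-x_k(z)=\frac1{2\pi i}\oint_{|\varphi(w)|=1+3\epsilon}\frac{\hat x_k(w)}{w-z}dw=\mathcal O(e^{-ck}).\tag{2.5}$$
By the maximum principle, $x_k=\mathcal O(e^{-ck})$ outside $\{|\varphi|<1+\epsilon\}$. Such bounds pass to derivatives.

Split the integral $\langle ge_k,e_l\rangle$ with smooth cutoffs, radial in $\varphi$ near $\partial D$ and radial in $z$ near $\partial\mathbb D$. Away from the boundary, all the $e_k$ are exponentially small. Near the boundary, a term with an exponentially small factor is $\mathcal O((1+|k|+|l|)^{-3})$, by integration by parts in the angle. For indices $-k,-l<0$, the remaining term near $\partial D$ is
$$\sqrt{kl}\int_{|w|>1}w^{-k-1}\bar w^{-l-1}\tilde g(w)\,dA(w).$$
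Here $\tilde g$ is smooth, compactly supported, and equal to $g_0$ on $|w|=1$, by (2.2). The $j$-th Fourier coefficient of $\tilde g-g_0$ on $|w|=r$ is $\mathcal O((r-1)(1+|j|)^{-2})$. This gives the first estimate in (2.4); the unit circle is treated in the same way. The second estimate holds because $\ell-\ell_k$ vanishes on the curve where $e_k$ concentrates. If $V=U=0$ and $g=1$, then $\tilde g$ is radial and equals $1$ near $|w|=1$. The displayed term is then $\delta_{kl}(1+\mathcal O(e^{-ck}))$, which proves the last claim.

Thus the Gram matrix is the identity plus a Hilbert–Schmidt matrix. It is injective by (2.3), hence invertible. Laurent polynomials are dense in $\mathcal H$, so we have a Riesz basis. The parameters range over a compact set (weak-$*$ for $\mu$), and by (2.4) the Gram matrix depends continuously on them in Hilbert–Schmidt norm. This gives uniformity. ∎

Write $\mathbf U=\sum_ju_j(\mathrm N(y_j)-N-1)$ and $\mathcal U=\sum_ju_j\nu(y_j)$.

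**Lemma 2.3.** *Let $s=\mu(D)$ and $\tilde\mu=\mu-(N+1)\delta_0$. For the series $f$, as $N\to\infty$,*
$$\mathbb E\Big[e^{2\int\ln|f|d\tilde\mu+\mathbf U};H\Big]=(1+o(1))\frac{\mathcal KN^s}{N!}\exp\Big(\frac12\iint\mathsf C\,d\tilde\mu\,d\tilde\mu+\int\ln|\varphi'|\,d\tilde\mu-\frac{\lambda s^2}2\Big)\mathbb Ee^{sX+\mathcal U}.\tag{2.6}$$

*Proof.* Replace $f$ by $f_d$ and put $J=d-N-1$. By Andréief's identity, the left side becomes
$$d^{\,s-N-1}\,d!\;e^{-(N+1)u}\det\Big(\int_Az^{j-1}\bar z^{k-1}e^{V+U}dA\Big)_{j,k=-N}^J.\tag{2.7}$$
Let $E(\mu,U)$ be the logarithm of the ratio of (2.7) to the main term in (2.6). We show that $E\to0$ when first $d\to\infty$ and then $N\to\infty$.

Let $W=\mathrm{span}(e_{-N},\dots,e_J)$, which is the span of the monomials in (2.7). Let $P$ and $P_\infty$ be the orthogonal projections onto $W$ and $\mathcal H$. Let $\pi$ and $\pi_-$ be the coordinate projections of $\mathcal H$, in the basis $(e_k)$, onto $W$ and onto the indices $k\le0$. By (2.4), $P-\pi=P(1-\pi)$ tends to $0$ in norm on $\mathcal H$. Also $P\to P_\infty$ strongly. The limits below are uniform by the compactness noted in Lemma 2.2.

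If the weight is multiplied by $e^{tg}$ with $g$ real, the first two derivatives of $\ln\det$ at $t=0$ are $\mathrm{Tr}(PgP)$ and $\|(1-P)gP\|_{HS}^2$.

*Step 1: directions of mass zero.* Let $U=0$, and let $\mu_1$ have mass zero. Then $h=\int\ln B_w\,d\mu_1(w)$ has a single-valued branch near $\overline A$. The derivative of the logarithm of (2.7) in the direction $\mu_1$ is $2\,\mathrm{Re}\,\mathrm{Tr}(PhP)$.

Shifting contours in (2.3) and using (2.5), we see that the matrix of multiplication by $h$ has entries $\mathcal O(e^{-c|k-l|})$. Hence $(1-\pi)h\pi$ has bounded trace norm, and $\mathrm{Tr}(PhP)=\mathrm{Tr}(\pi h\pi)+o(1)$. Each index $k\ge1$ contributes the mean of $h$ on $\partial\mathbb D$, which is purely imaginary. The other indices contribute
$$\frac{N+1}{2\pi i}\oint_{\partial D}h\frac{d\varphi}\varphi-\frac1{2\pi i}\oint_{\partial D}h\sum_{k=0}^NS\varphi^kR_k\,dz.$$
By (2.5) and the residue theorem,
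$$\sum_{k\ge0}S\varphi^kR_k(z)=\frac1{2\pi i}\oint\frac{S(z)\varphi'(w)\,dw}{S(w)(\varphi(w)-\varphi(z))(w-z)}=\Big(\ln\frac{\sqrt{\varphi'}}S\Big)'(z).$$
Integrating by parts and using (2.2), we obtain
$$2\,\mathrm{Re}\,\mathrm{Tr}(PhP)=-(N+1)\int\mathsf C(0,\cdot)\,d\mu_1+\iint\mathsf C\,d\mu\,d\mu_1+\int\ln|\varphi'|\,d\mu_1+o(1).$$
This matches the derivative of the right side of (2.6). So, up to $o(1)$, $E(\mu,0)$ depends only on $s$.

*Step 2: a direction of mass one.* The function $\ell$ continues harmonically across $\partial D$. Truncating it from below slightly under $-\lambda$ shows that $\ell=2\int\ln|B_w|\,d\mu_\star(w)$ on $A$, for a probability measure $\mu_\star$ compactly supported in $D$. By (2.2), $\int\mathsf C(\cdot,w)\,d\mu_\star(w)=\lambda$.

Take $\mu=s\mu_\star$. By (2.4), $\ell+\lambda\pi_-$ is a Hilbert–Schmidt operator from $\mathcal H$ to $L^2$. Since $\pi_-$ preserves $W$,
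$$(1-P)\ell P=(1-P)(\ell+\lambda\pi_-)P\longrightarrow(1-P_\infty)\ell P_\infty$$
in Hilbert–Schmidt norm. The weight is now $e^{s\ell}$. The functions $\psi^{k-1}\psi'$, $k\in\mathbb Z$, form an orthogonal basis of $\mathcal H$ that diagonalizes $P_\infty gP_\infty$ whenever $g$ is a function of $\ell$. In the $k$-th mode, $\ell$ has the law of $X_k$ tilted by $e^{sX_k}$. Hence
$$\|(1-P_\infty)\ell P_\infty\|_{HS}^2=\partial_s^2\ln\mathbb Ee^{sX}.$$
This is also the second logarithmic derivative of the right side of (2.6). So $E(\mu,0)$ is affine in $s$, up to $o(1)$.

*Step 3: two values.* Let $\mu=0$. The most singular term of $e_{-k}$, $k\ge1$, is $\sqrt k\,\varphi'(0)^{-k}z^{-k-1}$. By Lemma 2.2, the determinant in (2.7) equals
$$(\mathcal K+o(1))\frac{\varphi'(0)^{N(N+1)}}{N!\,J!}.$$
Since $d^{-N-1}d!/J!\to1$ and $\mathsf C(0,0)=2\ln\varphi'(0)$, we get $E(0,0)\to0$. The case $\mu=\delta_0$ is the same, with $N-1$ in place of $N$. Therefore $E(\mu,0)\to0$ for all $\mu$.

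*Step 4: switching on $U$.* Consider the weight $e^{V+tU}$, $0\le t\le1$. The operator $U-u\pi_-$ sends $e_k$ to a vector of norm $\mathcal O(e^{-c|k|})$, so it is trace class. Thus
$$\mathrm{Tr}(PUP)-(N+1)u\longrightarrow\mathrm{Tr}_{\mathcal H}(P_\infty U-u\pi_-).$$
Write $V=s\ell+2\,\mathrm{Re}\,h$ with $h$ holomorphic near $\overline A$. The functions $\psi^{k-1}\psi'e^{-h}$ form an orthogonal basis of $\mathcal H$. Let $\tilde\pi_-$ project onto those with $k\le0$. By Cauchy's formula, $\pi_--\tilde\pi_-$ is the contour integral operator with the holomorphic kernel
$$\frac{e^{h(w)-h(z)}\psi'(z)}{\psi(w)-\psi(z)}-\frac1{w-z}.$$
Its trace is $\frac1{2\pi i}\oint\big(h'-\frac{\psi''}{2\psi'}\big)dz=0$. We may therefore replace $\pi_-$ by $\tilde\pi_-$. Computed mode by mode, the trace is then $\partial_t\ln\mathbb Ee^{sX+t\mathcal U}$. Integrating in $t$ gives $E(\mu,U)\to0$.

It remains to pass from $f_d$ to $f$. Almost surely $f$ has no zeros on $\partial D$ or on the curves $\{\ell=y_j\}$, so the integrands converge in law by Lemma 2.1. Their moments of order $1+1/N$ are bounded in $d$, by the result just proved. Hence their expectations converge. ∎

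Fix $\epsilon_0>0$ with $\{|z|\le2\epsilon_0\}\subset D$. A function $F=\sum c_kz^k$ without zeros in this disk will be written
$$F=c_0\,e^{N\kappa+G},\qquad G=G_1z+G_2z^2+\cdots,\qquad\|G\|=\max_{|z|\le\epsilon_0}|G|.$$
Let $\mathbf P$ be the law of $f$, weighted by $|f(0)|^{-2(N+1)}\mathbf 1_H$ and normalized. Let $b$ be $b_+$ or $b_-$, and set $Y=\ln(mb^2|f(0)|^2/N)$.

Apply Lemma 2.3 with $\mu=s\delta_0+\mu_0$, where $\mu_0$ has mass zero, and use $\mathsf C(0,z)=2\ln\varphi'(0)-2\,\mathrm{Re}\,\kappa(z)$. Along any sequence with $\langle\Lambda_n\rangle\to y$, we get
$$\begin{aligned}\mathbf Ee^{sY+\mathbf U+2\int\mathrm{Re}\,G\,d\mu_0}\to{}&e^{s(y-\chi)+(1-\lambda)s^2/2}\,\mathbb Ee^{sX+\mathcal U}\\&\times\exp\Big(\int\big(\ln|\varphi'|+2(1-s)\mathrm{Re}\,\kappa\big)d\mu_0+\frac12\iint\mathsf C\,d\mu_0\,d\mu_0\Big).\end{aligned}\tag{2.8}$$

**Lemma 2.4.** *The following bounds hold for large $n$.*

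(a) *For each fixed $p$, $\mathbf Ee^{p\|G\|}\le C_p$.*

(b) *For $w\in\partial D$, $\mathbf E|e^{G(w)}|^2\le n^C$.*

(c) *For fixed $\mu_0$ of mass zero, and all $v\in\mathbb R$, $\omega\in\mathbb C$,*
$$\big|\mathbf Ee^{2\int\mathrm{Re}\,G\,d\mu_0+ivY+i\,\mathrm{Re}(\omega G_1)+i\mathbf U}\big|\le Ce^{-c(|v|+|\omega|)}.$$

*Proof.* (a) The norm $\|G\|$ is at most a constant times the mean of $|\mathrm{Re}\,G|$ on $|z|=2\epsilon_0$. Use Jensen's inequality and (2.8), with $\mu_0$ a multiple of $\delta_z-\delta_0$.

(b) We bound (2.7) with $s=0$, $U=0$ and $e^V=|B_w(z)/z|^2$. The mean of $e^V$ on $|z|=r$ is $1+\mathcal O((1-r)^2)$. By the Hadamard–Fischer inequality, the indices $k\ge1$ therefore contribute at most $C/J!$.

What is left is the Gram determinant of $z^{-k}(1-w/z)$, $1\le k\le N+1$, for the weight $|S|^2$, where $S=1/(1-\bar wz)$. Form the $x_k$ with this $S$. A triangular change of basis leads to the functions $x_k-x_k(w)w/z$, $1\le k\le N+1$, and produces the factor $|w|^{2(N+1)}\varphi'(0)^{(N+1)(N+2)}$. By (2.5), $\|x_k\|^2=(1+\mathcal O(1/k))/k$ and $x_k(w)=\mathcal O(1)$. In the exterior product of the new functions, $1/z$ can occur at most once. Their Gram determinant is thus at most $n^C/N!$. Fatou's lemma and (2.6) with $\mu=0$ now give
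$$\mathbf E|f(w)/f(0)|^2\le n^C|w|^{2N}\varphi'(0)^{2N}=n^C|e^{N\kappa(w)}|^2.$$

(c) For $f_d$, the phase is a constant plus $\sum_jg(z_j)$, where
$$g=v\ln|z|^2+\mathrm{Re}\big(\omega(\bar z-1/z)\big)+U.$$
Let $P$ be the projection associated with the weight given by $\mu_0$. It suffices to bound $\det(Pe^{ig}P|_W)$ uniformly for large $d$. We use the standard inequality
$$|\det(Pe^{ig}P|_W)|^2=\det\big(1-Pe^{-ig}(1-P)e^{ig}P\big)\le\exp\big(-\|(1-P)e^{ig}P\|_{HS}^2\big).$$

Put $\sigma=|v|+|\omega|$. Near $\partial\mathbb D$, the first two derivatives of $g$ are $\mathcal O(\sigma)$. Its normal derivative is $2v+2\,\mathrm{Re}(\omega\bar z)$, so $|\nabla g|\ge c\sigma$ near some arc $I$ of fixed length. For $k_0\le k\le\sigma$, with $k_0$ a large constant, the box
$$\{1-2/k<|z|<1-1/k,\ z/|z|\in I\}$$
carries a fixed fraction of the norm of $e_k$. Fill a fixed fraction of it with disjoint disks of radius $\epsilon/\sigma$, with $\epsilon$ small and fixed.

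On each disk, $|e_k|$ is comparable to a constant. The anti-holomorphic linear term in the Taylor expansion of $e^{ig}$ has size at least $c\epsilon$ and is orthogonal to holomorphic functions. The quadratic remainder is $\mathcal O(\epsilon^2)$. So $e^{ig}e_k$ is at distance at least $c$ from all holomorphic functions. Summing over $k$ and using the Riesz basis property, we get $\|(1-P)e^{ig}P\|_{HS}^2\ge c\sigma-C$. ∎

We next estimate the Gaussian cost of the low coefficients. Let $Z$ have density $m^{-1}e^{-|Z|^2+\mathrm{Re}(\beta Z^2)}$ with respect to $dA$. Then $\mathbb E|Z|^2=m^2$ and $\mathbb EZ^2=m^2\bar\beta$. Define
$$\mathcal Q(G)=2\,\mathrm{Re}\,\mathbb E_Z[\kappa_4Z^4+G_2Z^2]+2\,\mathbb E_Z\big[(\mathrm{Re}(\kappa_3Z^3+G_1Z))^2\big].$$
With $\epsilon_1=e^{-3}\epsilon_0$, put
$$\mathcal N_0=\sum_{k\le n/2}\frac{|c_k|^2}{a_k^2},\qquad\mathcal J=n\int_{|z|<\epsilon_1}|F|^2e^{-n|z|^2}dA.$$

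**Lemma 2.5.** *We have*
$$\mathcal N_0\ge\mathcal J-|c_0|^2e^{2\|G\|-n},\qquad\mathcal N_0\ge m|c_0|^2e^{-C(\ln n+\|G\|)/n}.\tag{2.9}$$
*Uniformly for $\|G\|\le\ln^2n$,*
$$\mathcal J=m|c_0|^2\Big(1+\frac{\mathcal Q(G)-\chi(n-N)+o(1)}n\Big).\tag{2.10}$$

*Proof.* By orthogonality, $\mathcal J\le\mathcal N_0+n\sum_{k>n/2}|c_k|^2\epsilon_1^{2k}$. Cauchy's estimate gives $|c_k|^2\le|c_0|^2e^{N+2\|G\|}\epsilon_0^{-2k}$, and the first inequality follows.

Let $\tilde G=G-(n-N)\kappa$. Then $\mathcal J/|c_0|^2$ is the integral of $e^{2\mathrm{Re}\,\tilde G}$ against the measure $ne^{-n(|z|^2-2\mathrm{Re}\,\kappa)}dA$ on $|z|<\epsilon_1$. By (1.1) and Laplace's method, this measure has mass $m+\mathcal O(1/n)$, and its integrals of $z$ and $|z|^2$ are $\mathcal O(1/n)$. Jensen's inequality gives the second bound when $\|G\|\le n/4$. For larger $\|G\|$ it follows from $\mathcal N_0\ge|c_0|^2$.

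For (2.10), substitute $z=Z/\sqrt n$. The non-Gaussian part of the exponent is
$$2\,\mathrm{Re}\Big(\frac{\kappa_3Z^3+\tilde G_1Z}{\sqrt n}+\frac{\kappa_4Z^4+\tilde G_2Z^2}n\Big)+\mathcal O\Big(\frac{(1+|Z|^5)\ln^2n}{n^{3/2}}\Big).$$
The region $|Z|>\ln^2n$ is negligible. Expanding gives $\mathcal J=m|c_0|^2(1+(\mathcal Q(\tilde G)+o(1))/n)$, and $\mathcal Q(\tilde G)=\mathcal Q(G)-\chi(n-N)$. ∎

**Lemma 2.6.** *As $n\to+\infty$,*
$$\mathbb E_\pm[e^{i\mathbf U};H]=\mathcal Ke^{\mathcal I}\,\Pi\,\big(p_U(\langle\Lambda_n\rangle)+o(1)\big),$$
*where*
$$p_U(y)=\frac1{2\pi}\int_{\mathbb R}\mathbb E[e^{ivX+i\mathcal U}]\,e^{ivy-(1-\lambda)v^2/2}dv.$$
*Moreover, with $\mathbb P_\pm(\cdot\,|H)$-probability $1-o(1)$,*
$$|c_0|^2\le2n,\qquad\int_{\partial D}|e^G|^2|dz|\le e^{\ln^2n}.\tag{2.11}$$

*Proof.* With respect to the law of $F=bf$, the measure $\mathbb P_\pm$ has density
$$e^{-\mathcal N}\prod_{k=0}^L\frac{b^2}{a_k^2},\qquad\mathcal N=\sum_{k\le L}|c_k|^2(a_k^{-2}-b^{-2})\ge(1-e^{-cn})\mathcal N_0.$$
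By (2.1), and (2.6) with $\mu=0$,
$$\mathbb E_\pm[e^{i\mathbf U};H]=(1+o(1))\,\mathcal K\,\Pi\,\mathbf E[e^{i\mathbf U}\mathcal R],\qquad\mathcal R=\frac{(m|c_0|^2)^{N+1}}{N!}e^{-\mathcal N-\chi(n-N)}.$$
Note that $m|c_0|^2=Ne^Y$. The function $\mathsf k_N(x)=(Ne^x)^{N+1}e^{-Ne^x}/N!$ is a probability density of width $N^{-1/2}$ around $0$. We claim that $\mathcal R$ can be replaced by $\mathcal R'=\mathsf k_N(Y)e^{-\mathcal Q(G)}$.

By (2.9), each of $\mathcal R,\mathcal R'$ is at most
$$n^Ce^{C\|G\|}\,\mathsf k_N\big(Y+\mathcal O((\ln n+\|G\|)/n)\big).$$
By Lemma 2.4(a),(b) and the Markov and Cauchy–Schwarz inequalities, both have expectation $o(1)$ outside the event where $\|G\|\le\ln^2n$, $|Y|\le n^{-1/3}$ and (2.11) hold. We work on this event. The residue theorem gives
$$F_L(z)-F(z)\mathbf 1_D(z)=\frac{z^{L+1}}{2\pi i}\oint_{\partial D}\frac{F(w)}{w^{L+1}}\frac{dw}{z-w}.\tag{2.12}$$
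On $\partial D$ we have $|e^{N\kappa}|\asymp b|w|^N$ and $|w|\le1-c$. So $F/w^{L+1}$ has norm at most $be^{-cK}$ in $L^2(\partial D)$. The Cauchy transform is bounded from $L^2(\partial D)$ to $L^2((1+|z|^2)^{-2}dA)$, and
$$(1+|z|^2)^2|z|^{2L+2}e^{-n|z|^2}\le Cb^{-2}.$$
Hence (2.12) has norm $\mathcal O(e^{-cK})$ in $L^2(ne^{-n|z|^2}dA)$. By (1.1) and (2.11), the norm of $F$ on $D\cap\{|z|\ge\epsilon_1\}$ is $\mathcal O(e^{-cn})$. Therefore
$$\mathcal N\le n\int_{\mathbb C}|F_L|^2e^{-n|z|^2}dA\le\mathcal J+o(1).$$
The reverse inequality follows from (2.9). By (2.10),
$$\mathcal N=m|c_0|^2+\mathcal Q(G)-\chi(n-N)+o(1),$$
so $\mathcal R=(1+o(1))\mathcal R'$ uniformly on our event.

It remains to compute $\mathbf E[e^{i\mathbf U}\mathcal R']$, and we may assume $\langle\Lambda_n\rangle\to y$. Every real linear functional of $(G_1,G_2)$ has the form $2\int\mathrm{Re}\,G\,d\mu_0$. By (2.8), after tilting by $e^{sY+\mathbf U}$ the pair $(G_1,G_2)$ is asymptotically Gaussian. Appendix B shows that $e^{-\mathcal Q}$ has limiting mean $e^{\mathcal I+s\chi}$ under this tilt. Thus
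$$\mathbf Ee^{sY+\mathbf U-\mathcal Q(G)}\to e^{\mathcal I+sy+(1-\lambda)s^2/2}\,\mathbb Ee^{sX+\mathcal U}.$$
By Vitali's theorem this also holds for complex $s,u_j$.

Now $e^{-\mathcal Q}$ is $e^{-2m^2\mathrm{Re}(\bar\beta G_2)}$ times a Gaussian function of $G_1$. Writing the latter as a Fourier integral, we get from Lemma 2.4(c) that
$$|\mathbf Ee^{ivY+i\mathbf U-\mathcal Q}|\le Ce^{-c|v|}.$$
So the image under $Y$ of the measure $e^{i\mathbf U-\mathcal Q}d\mathbf P$ has a density, which converges uniformly to a bounded continuous function. Its limiting value at $0$ is $e^{\mathcal I}p_U(y)$. Integrating against $\mathsf k_N$ proves the formula. Since $p_0>0$ by Lemma 1.1, the discarded event has conditional probability $o(1)$. ∎

From now on $D$ and $\varphi$ have their original meaning. Under each of $\mathbb P,\mathbb P_+,\mathbb P_-$, the conditions
$$|\xi_k|\le(n+k)^2\ \text{ for all }k,\qquad|\xi_0|\ge e^{-n^3}\tag{2.13}$$
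fail with probability $\mathcal O(e^{-n^3})=o(\Pi)$. They imply
$$|F-F_{N+j}|\le e^{-cj}\,b\,|z|^N\qquad(j\ge\ln^2n)\tag{2.14}$$
on each fixed compact subset of $\mathbb D$. On $\partial D_\eta$, $|\eta|\le\delta$, we have $b|z|^N\asymp|e^{N\kappa}|$.

**Lemma 2.7.** *Let $\eta\in\{0,\delta\}$. Under each of $\mathbb P,\mathbb P_+,\mathbb P_-$, the event*
$$H_\eta\cap\Big\{\min_{\partial D_{\eta-\delta}}|Fe^{-N\kappa}|<e^{-\ln^4n}\Big\}$$
*has probability $o(\Pi)$.*

*Proof.* Assume this event and (2.13). For $0\le j\le n/2$, put
$$\gamma_j=\partial D_{\eta-\delta+j\delta/n},\qquad\Xi_j=\max_{\gamma_j}\big(-\ln|Fe^{-N\kappa}|\big).$$
The harmonic function $\ln|Fe^{-N\kappa}|$ is at most $Cn$ on $D_\eta$ and at least $-n^3$ at $0$. By Harnack's inequality, $\Xi_j\le n^8$, and its gradient on $\gamma_j$ is $\mathcal O(n^{12})$. The $\Xi_j$ are nondecreasing and $\Xi_0>\ln^4n$, so they cannot double at every step. Hence there are $j$ and $x\in\{2^i\ln^4n:i\ge0\}$, $x\le n^8$, with $x\le\Xi_j\le\Xi_{j+1}\le4x$. Up to an error $1$, the maximum $\Xi_j$ is attained at a point $z_0$ of a deterministic net of $n^C$ points on $\gamma_j$.

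Fix $j,x,z_0$; there are at most $n^C$ choices. Let $D'$ be the interior of $\gamma_{j+1}$. Put $p=F_{M'}$, where $M'=N+\lceil C'x\rceil$ and $C'$ is a large constant. By (2.14), $|p/F-1|\le\frac12$ on $\overline{D'}$. Together with the Borel–Carathéodory inequality, this gives
$$p\ne0\text{ on }D',\qquad\|G_p\|\le Cx,\qquad|p(z_0)|\le Ce^{-x+N/2}|z_0|^N,\tag{2.15}$$
where $G_p$ is the function $G$ associated with $p$.

Let $v_k$ be the variance of $c_k$, and put $\|p\|^2=\sum|c_k|^2/v_k$ and $t=\lceil\ln^2n\rceil$. Apply Markov's inequality to $|p(z_0)|^{-2t}$, pass from coefficients to zeros, and integrate out the leading coefficient. The probability of (2.15) is then at most
$$\big(Ce^{-2x+N}|z_0|^{2N}\big)^t\,\frac{(M'-t)!}{M'!\prod_{k\le M'}v_k}\int\frac{\prod_{i<l}|z_i-z_l|^2}{|p(z_0)|^{2t}\,\|p\|^{2(M'+1-t)}}\prod_{i=1}^{M'}dA(z_i).\tag{2.16}$$
Here $p=\prod_{i=1}^{M'}(z-z_i)$ is monic and satisfies the first two conditions in (2.15).

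For $N+1-t$ of the factors $\|p\|^2$ we use (2.9), which gives $\|p\|^2\ge m|p(0)|^2e^{-Cx/n}$. For the others, let $N<k\le M'$, and set $\rho_k^2=k/n$ under $\mathbb P$ and $\rho_k=1$ under $\mathbb P_\pm$. Then $v_l\rho_k^{2l}$ is largest at $l=k$. Jensen's formula and Parseval's identity give
$$\prod_i\max(|z_i|,\rho_k)^2\le v_k\rho_k^{2k}\|p\|^2.$$
By Andréief's identity, (2.16) is at most
$$\big(Ce^{-2x+N}|z_0|^{2N}\big)^t(M'-t)!\;e^{Cx}m^{-N}\prod_{k\le N}v_k^{-1}\prod_{k=N+1}^{M'}\rho_k^{2k}\cdot\Gamma.\tag{2.17}$$
Here $\Gamma$ is the Gram determinant of the functions $z^l/\big(z^{N+1-t}(z-z_0)^t\big)$, $0\le l<M'$, on $\mathbb C\setminus D'$ with weight $\prod_k\max(|z|,\rho_k)^{-2}$.

Replace the numerators $z^l$ by $z^{N-t}(z-z_0)^i$, $0\le i<t$, and $z^l(z-z_0)^t$, $0\le l<M'-t$. The determinant of this change of basis is the resultant $\pm z_0^{t(N-t)}$. The new functions fall into three groups.

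- The $t$ functions $z^{-1}(z-z_0)^{-i}$, $1\le i\le t$. Since $\mathrm{dist}(z_0,\partial D')\ge cn^{-5}$, each has squared norm at most $n^{Ct}\prod_k\rho_k^{-2}$.
- The functions $z^{-2},\dots,z^{-(N-t+1)}$. Pass to the $x_l$ of $D'$ with $S=1$. They have no residue, and $\int_{\mathbb C\setminus D'}|x_l|^2dA=(1+\mathcal O(e^{-cl}))/l$ by (2.5). So this group has Gram determinant at most $\frac{Ce^{(N-t)(N-t+1)/2}}{(N-t)!}\prod_k\rho_k^{-2(N-t)}$.
- The functions $z^{l-1}$, $0\le l<M'-N$. Using $\max(|z|,\rho_k)\ge|z|$ for $k\le N+l+1$, we bound the squared norm by $C\prod_{k>N+l+1}\rho_k^{-2}$.

By the Hadamard–Fischer inequality,
$$\Gamma\le|z_0|^{-2t(N-t)}\,n^{Ct^2}e^{Cx}\,\frac{e^{(N-t)(N-t+1)/2}}{(N-t)!}\prod_{k=N+1}^{M'}\rho_k^{-2(k-1)}.$$
Both $(M'-t)!/(N-t)!$ and $\prod_k\rho_k^2$ are at most $n^{Cx}$. Hence (2.17) is at most
$$\Pi\exp\big(-2tx+C(t^2+x)\ln n\big)\le\Pi\,e^{-\ln^6n}.$$
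Summing over $j,x,z_0$ proves the lemma. ∎

*End of the proof of Theorem 1.2.* Put $M_1=N+\lceil\ln^5n\rceil$. Let $\mathcal E_\eta$ be the event that $F_{M_1}$ has no zeros in $D_\eta$ and that $|F_{M_1}e^{-N\kappa}|\ge\frac12e^{-\ln^4n}$ on $\partial D_\eta$. By Lemma 2.7, (2.14) and Rouché's theorem,
$$H_\delta\subset\mathcal E_0\subset H_0\subset\mathcal E_{-\delta}\subset H_{-\delta}\tag{2.18}$$
up to events of probability $o(\Pi)$, under all three laws. Comparing Gaussian densities by means of (2.1), we find that events depending only on $c_0,\dots,c_M$ satisfy
$$\mathbb P_-\le e^{CK^3/n}\,\mathbb P,\qquad\mathbb P\le e^{CK^3/n}\,\mathbb P_+.\tag{2.19}$$
Consequently, up to errors $o(\Pi)$,
$$\mathbb P_-(H_\delta)\le\mathbb P(\mathcal E_0)\le\mathbb P(H)\le\mathbb P(\mathcal E_{-\delta})\le\mathbb P_+(\mathcal E_{-\delta})\le\mathbb P_+(H_{-\delta}).\tag{2.20}$$
By Lemma 2.6, the two ends have the same asymptotics. Using (1.2), we obtain
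$$\mathbb P(H)=(1+o(1))\frac{\mathcal Ke^{\mathcal I}}{\sqrt{2\pi}}\;\Pi\;e^{-\langle\Lambda_n\rangle^2/2}\,\Psi(\Lambda_n).$$

Write $N+1=n+\alpha$, so that $\alpha=\mathcal O(\ln n)$. The expansion of the Barnes function gives
$$\ln\prod_{k=1}^N\frac{e^kk!}{n^k}=-\frac{n^2}4+\frac{\alpha^2}2+\frac{n+\alpha}2\ln\frac{2\pi n}e-\frac{\ln n}{12}+\zeta'(-1)+o(1).$$
Since $\langle\Lambda_n\rangle=-\alpha-\frac12\ln n-c_\star$, all terms containing $\alpha$ cancel:
$$\ln\Pi-\frac{\langle\Lambda_n\rangle^2}2=-\frac{n^2}4+\frac{n\ln n}2+C_3n-\frac12\Big(\frac{\ln n}2+c_\star\Big)^2-\frac{\ln n}{12}+\zeta'(-1)+\chi+o(1).$$
Theorem 1.2 follows. ∎

## 3. Proof of Theorem 1.4

Since $\lambda<1$, the integral in Lemma 2.6 is Gaussian, and
$$\frac{p_U(\langle\Lambda_n\rangle)}{p_0(\langle\Lambda_n\rangle)}=\frac{\mathbb E[w_ne^{i\mathcal U}]}{\mathbb E[w_n]}.$$
Apply Lévy's continuity theorem along subsequences on which $\langle\Lambda_n\rangle$ converges. This proves the theorem under $\mathbb P_+(\cdot\,|H_{-\delta})$, for the level curves of the annulus $\mathbb D\setminus\overline{D_{-\delta}}$. For large $n$, the curve $\{\ell=y_j\}$ lies between the levels $y_j\pm\epsilon$ of that annulus. Since $\nu$ is almost surely constant near $y_j$, the result also holds for the original curves.

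Write $\mathcal E=\mathcal E_{-\delta}$. All terms in (2.20) are asymptotically equal. By (2.18), conditioning $\mathbb P$ on $H$, or $\mathbb P_+$ on $H_{-\delta}$, is therefore the same as conditioning on $\mathcal E$, up to $o(1)$ in total variation. By (2.19), the laws of $F_M$ under $\mathbb P(\cdot\,|\mathcal E)$ and $\mathbb P_+(\cdot\,|\mathcal E)$ are also at distance $o(1)$. It remains to show that, under both laws, $F$ and $F_M$ have the same number of zeros inside $\gamma=\{\ell=y_j\}$ with probability $1-o(1)$.

Write
$$\frac{F_M(z)}{bz^{M_1+1}}=\frac{c_{M_1+1}}b+T(z).$$
Use (2.11), (2.12) with $N$ in place of $L$, and (2.13) for the coefficients of index above $N$. They show that $|T|\le e^{C\ln^5n}$ in a fixed neighborhood of $\gamma$, with conditional probability $1-o(1)$ under $\mathbb P_+$. This event depends only on $F_M$, so the same is true under $\mathbb P$. On it, the curve $T(\gamma)$ has length at most $e^{C\ln^5n}$.

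The variable $c_{M_1+1}/b$ has a bounded density and is independent of $(T,\mathcal E)$. With $c$ as in (2.14), it falls within distance $e^{-cK/2}$ of $-T(\gamma)$ with conditional probability $o(1)$. Otherwise, on $\gamma$,
$$|F_M|\ge e^{-cK/2-C\ln^5n}\,b|z|^N>|F-F_M|,$$
and Rouché's theorem completes the proof. ∎

## Appendix A. Proof of Lemma 1.1

By Lemma 2.2, $\mathcal K$ is the Fredholm determinant of a positive invertible matrix, so it is positive.

We have $\mathrm{Var}\,X_k=\mathcal O(k^{-2})$, so the series $X$ converges. With $g(x)=\ln(\sinh(\lambda x/2)/x)$,
$$\partial_s^2\ln\mathbb Ee^{sX}=\sum_kg''(s+k).$$
The product formula for $\sinh$ shows that the derivative of this sum is $2\sum_k\sum_{j\ne0}(s+k+j\tau)^{-3}$. By the Jacobi triple product,
$$\Theta(s)=\prod_{j\ge1}\frac{\sin\pi(j\tau+s)\,\sin\pi(j\tau-s)}{\sin^2\pi j\tau},$$
so the same double sum equals $(\ln\Theta)'''$. Thus $\partial_s^2\ln\mathbb Ee^{sX}-(\ln\Theta)''$ is constant. Integrating over a period shows that the constant is $\int_{\mathbb R}g''=\lambda$. Since $X$ is centered, $\Theta$ is even and $\Theta(0)=1$, the first identity in (1.2) follows.

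Quasi-periodicity of $\theta_1$ gives $|\Theta(y+iv)|\le Ce^{\lambda v^2/2-\pi|v|}$. As $\lambda\le1$, the function $\Psi$ is well defined, continuous and periodic. Shifting the contour from $s=iv$ to $s=-y+iv$ proves the second identity.

The left side of that identity is the density at $-y$ of the sum of $X$ and an independent centered Gaussian of variance $1-\lambda$. This density is real-analytic, by the bound on $\Theta$. It is log-concave, because each $X_k$ has a log-concave law. Hence it vanishes nowhere. ∎

## Appendix B. A Gaussian integral

Consider the limiting law of $G$ in (2.8), tilted by $e^{sY+\mathbf U}$. Its mean is $\frac12\ln(\varphi'/\sqrt e)+(1-s)\kappa$. For the centered coefficients $\hat G_j$, the moments $\mathbb E\hat G_j\hat G_k$ and $\mathbb E\hat G_j\overline{\hat G_k}$ are the coefficients of $z^jw^k$ and $z^j\bar w^k$ in
$$\ln\frac{\varphi(z)-\varphi(w)}{z-w}\qquad\text{and}\qquad\ln\frac{1-z\bar w}{1-\varphi(z)\overline{\varphi(w)}},$$
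respectively. Since $\varphi=\sqrt e\,ze^{-\kappa}$, we find $\mathbb EG_1=0$, $\mathbb EG_2=-(s+\frac12)\frac\beta2$, and
$$\mathbb E|\hat G_1|^2=e-1,\qquad\mathbb E\hat G_1\overline{\hat G_2}=0,\qquad\mathbb E|\hat G_2|^2=\tfrac{e^2-1}2,$$
$$\mathbb E\hat G_1^2=-\tfrac\beta2,\qquad\mathbb E\hat G_1\hat G_2=-\kappa_3,\qquad\mathbb E\hat G_2^2=-\kappa_4-\tfrac{\beta^2}4.$$
Put $\Omega=G_1+3m^2\bar\beta\kappa_3$. Wick's formula gives
$$\mathcal Q=6m^4\mathrm{Re}(\bar\beta^2\kappa_4)+6m^6\big(|\kappa_3|^2+\mathrm{Re}(\bar\beta^3\kappa_3^2)\big)+2m^2\mathrm{Re}(\bar\beta G_2)+m^2\big(|\Omega|^2+\mathrm{Re}(\bar\beta\Omega^2)\big).$$
The term in $G_2$ contributes to $\ln\mathbb Ee^{-\mathcal Q}$ the amount
$$\Big(s+\frac12\Big)\chi+m^4\Big(\frac{e^2-1}2|\beta|^2-\frac{|\beta|^4}4-\mathrm{Re}(\bar\beta^2\kappa_4)\Big),$$
and it shifts the mean of $\Omega$ to $\omega=4m^2\bar\beta\kappa_3$.

After a rotation we may take $\beta$ real. Then $\mathrm{Re}\,\Omega$ and $\mathrm{Im}\,\Omega$ are independent, with variances $(e-1\mp\beta/2)/2$. The last term of $\mathcal Q$ is $\frac{(\mathrm{Re}\,\Omega)^2}{1-\beta}+\frac{(\mathrm{Im}\,\Omega)^2}{1+\beta}$, and it contributes
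$$-\ln\big(m\sqrt\Delta\big)-\frac{e|\omega|^2+\frac32\mathrm{Re}(\bar\beta\omega^2)}\Delta.$$
Adding the contributions gives $\ln\mathbb Ee^{-\mathcal Q}=\mathcal I+s\chi$.
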